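\documentclass[12pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Dirichlet problem for constant scalar curvature]{The Dirichlet problem for K\"ahler metrics of constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a Dirichlet problem for the scalar curvature equation on compact K\"ahler manifolds with boundary. In particular, every K\"ahler class contains metrics of constant scalar curvature, with no stability condition and no convexity of the boundary. If the boundary is strictly pseudoconvex, the class also contains complete ones. The starting point is a complex version of the boundary gradient estimate of Le and Savin for the linearized Monge-Amp\`ere equation.
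\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is a boundary value problem for K\"ahler metrics with prescribed scalar curvature. Given a compact K\"ahler manifold $(X,\omega)$ with boundary, of complex dimension $n\ge2$, we look for a K\"ahler form $\omega_u:=\omega+\ddb u$ whose scalar curvature $S(\omega_u)$ satisfies
\begin{equation}\label{DP}
\left\{
\begin{alignedat}{2}
S(\omega_u)&=s \quad&&\text{in } X,\\
u&=0 &&\text{on } \p X,\\
\omega_u^n&=e^{\psi}\omega^n \quad&&\text{on } \p X.
\end{alignedat}
\right.
\end{equation}
This fourth order equation is equivalent to the system
$$\omega_u^n=e^F\omega^n,\qquad L_uF=\tr_u\Ric(\omega)-s,$$
where $\tr_u$ is the trace with respect to $\omega_u$ and
$$L_uv:=\tr_u(\ddb v)$$
is the linearized complex Monge-Amp\`ere operator. Thus \eqref{DP} is the Dirichlet problem for the pair $(u,F)$.

On a closed manifold there are obstructions to constant scalar curvature. Chen and Cheng \cite{CC1,CC2} established a priori estimates for the system above and proved existence when the Mabuchi energy is proper. For Hermitian Yang-Mills metrics, Donaldson \cite{D} discovered that the obstructions disappear in the presence of a boundary. It is natural to ask whether the same happens for scalar curvature. To our knowledge this has remained open, and the solvability of \eqref{DP} with general data was not known even for $s=0$ in a ball of $\C^2$.

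Two neighboring problems are well understood. The Dirichlet problem for the complex Monge-Amp\`ere equation was solved by Caffarelli, Kohn, Nirenberg and Spruck \cite{CKNS}, and under a subsolution condition by Guan \cite{G} and Guan and Li \cite{GL}. The real counterpart of \eqref{DP} is the second boundary value problem for the affine mean curvature and Abreu equations in uniformly convex domains, solved by Trudinger and Wang \cite{TW}, Chau and Weinkove \cite{CW} and Le \cite{L}.

We answer the question affirmatively. If $\Ric(\omega)\ge\kappa\omega$, then \eqref{DP} has a smooth solution for all $s\le n\kappa$ and $\psi\le0$, whatever the shape of $\p X$. If $\p X$ is pseudoconvex and $\kappa<0$, then $\psi$ can be arbitrary; see Theorems \ref{main} and \ref{main-psc}. As an application, we construct complete metrics of constant scalar curvature in every K\"ahler class when $\p X$ is strictly pseudoconvex; see Theorem \ref{main-complete}. The complete K\"ahler-Einstein metrics of Cheng and Yau \cite{CY} (see also \cite{vC}) require a positive canonical bundle and lie in a multiple of its class. Complete examples with symmetry were constructed by Hwang and Singer \cite{HS}.

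The main difficulty is the estimate of the second derivatives of $u$ on $\p X$. The maximum principle bounds $F$, but the boundary estimates of \cite{CKNS,G,GL} also depend on its derivatives. The recent estimates of Huang and Zhang \cite{HZ} depend on its H\"older norm. In the real case such a norm is supplied by the Harnack inequality of Caffarelli and Guti\'errez \cite{CG}, whose proof rests on the convexity of sections.

We use instead an idea of Le and Savin \cite{LS}: solutions of the linearized equation can be controlled at the boundary from bounds on the determinant, with no ellipticity constants, because the potential $u$ itself provides barriers. The analogue of their boundary gradient estimate \cite[Proposition 6.1]{LS} says that $F-\psi$ vanishes linearly at $\p X$. Hence, near $\p X$, the function $(F-\psi)^2$ is a subsolution up to a {\it small} error. Our key observation is that a large multiple of it, added to a small multiple of the squared oscillation of the gradient of $u$, absorbs the derivatives of $F$ in the differentiated Monge-Amp\`ere equation. The mixed second derivatives on $\p X$ are then bounded by a constant plus a small fraction of themselves. To pass from the boundary to the interior we adapt the computations of Chen and Cheng \cite{CC1}.

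Section \ref{results} contains the precise statements, and Section \ref{tools} collects the known results that we use. Sections \ref{bdr-sec} and \ref{second-sec} deal with the behavior of $F$ and of the second derivatives of $u$ at the boundary. The a priori estimate is completed in Section \ref{est-sec}, and the existence theorems are proved in Sections \ref{exist-sec} and \ref{complete-sec}.

\section{Statement of the main results}\label{results}

Throughout, $X$ is a compact connected domain with smooth nonempty boundary in a K\"ahler manifold $(M,\omega)$ of dimension $n\ge2$. We write $X=\{\rho\ge0\}$, where $\rho$ is smooth, positive in the interior of $X$, and $d\rho\ne0$ on $\p X$. For a volume form $\mu$ with local density $e^h$ we set $\Ric(\mu)=-\ddb h$. Then
$$\Ric(\omega_u)=\Ric(\omega_u^n),\qquad S(\omega_u)=\tr_u\Ric(\omega_u).$$
Solutions are always required to satisfy $\omega_u>0$ up to the boundary.

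Our main theorem is the following.

\begin{thm}\label{main}
Let $\mu$ be a smooth volume form on $X$ and $\kappa\in\R$ a constant such that
$$\mu\le\omega^n,\qquad \Ric(\mu)\ge\kappa\omega.$$
Assume that $s\in C^\infty(X)$ and $\psi\in C^\infty(\p X)$ satisfy
$$s\le n\kappa\quad\text{in }X,\qquad e^\psi\omega^n\le\mu\quad\text{on }\p X.$$
Then \eqref{DP} has a solution $u\in C^\infty(X)$ with $u\ge0$.
\end{thm}

\begin{rem}
One can always take $\mu=\omega^n$ and $\psi=0$, with $\kappa$ a lower bound for the Ricci curvature of $\omega$. So for every $(X,\omega)$ and every constant $s\le n\kappa$ there is a metric $\omega_u$ of constant scalar curvature $s$, with $u=0$ and $\omega_u^n=\omega^n$ on $\p X$. For example, $X$ can be the complement of a small ball in any closed K\"ahler manifold.
\end{rem}

The restriction on $\psi$ can be removed when $\p X$ is pseudoconvex, that is, when $-\ddb\rho\ge0$ on the complex tangent spaces of $\p X$.

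\begin{thm}\label{main-psc}
a) Assume that $\p X$ is pseudoconvex and that $\Ric(\omega)\ge\kappa\omega$ with $\kappa<0$. Then \eqref{DP} has a solution $u\in C^\infty(X)$ for all smooth $s\le n\kappa$ and all $\psi\in C^\infty(\p X)$.

b) Let $\Omega\subset\C^n$ be a smooth bounded strictly pseudoconvex domain. For all $\varphi,\psi\in C^\infty(\p\Omega)$ and all nonpositive $s\in C^\infty(\overline\Omega)$ there is a strictly plurisubharmonic $U\in C^\infty(\overline\Omega)$ with
$$S(\ddb U)=s\quad\text{in }\Omega,\qquad U=\varphi,\quad\det(U_{i\bar j})=e^\psi\quad\text{on }\p\Omega.$$
\end{thm}

By solving \eqref{DP} on an exhaustion we obtain complete metrics.

\begin{thm}\label{main-complete}
Assume that $\p X$ is strictly pseudoconvex. There is $s_0<0$, depending on $(X,\omega)$, such that for every constant $s\le s_0$ the interior of $X$ carries a complete K\"ahler metric $\omega+\ddb\Phi$ with bounded curvature and scalar curvature $s$.
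\end{thm}

These theorems rest on an a priori estimate for the system
\begin{equation}\label{sys}
\left\{
\begin{alignedat}{3}
\omega_u^n&=e^F\omega^n,\quad& L_uF&=a+\tr_u\theta\quad&&\text{in }X,\\
u&=0,& F&=\psi&&\text{on }\p X,
\end{alignedat}
\right.
\end{equation}
where the functions $a$, $\psi$ and the real $(1,1)$-form $\theta$ are smooth near $X$. For Theorem \ref{main-complete} the estimate must not depend on the size of $X$. We therefore fix constants $A_0,A_1,\dots$ with the following properties:
\begin{enumerate}
\item[(i)] each $p\in X$ is the center of a holomorphic chart $\overline B_1\subset\C^n$ of $M$ in which $(\omega_{i\bar j})\ge A_0^{-1}I$, and the $C^k$ norms of $\omega$, $\rho$, $a$, $\theta$, $\psi$ are at most $A_k$ for all $k\ge0$;
\item[(ii)] $\rho+|\p\rho|_\omega\ge A_0^{-1}$ in $X$;
\item[(iii)] $\int_Xe^{-A_0\, \mathrm{dist}(p,\cdot)}\,\omega^n\le A_0$ for each $p\in X$.
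\end{enumerate}
For fixed data such constants exist by compactness.

\begin{thm}\label{main-est}
Let $(u,F)$ be a smooth solution of \eqref{sys} with
\begin{equation}\label{hyp}
0\le u\le\Lambda,\qquad F\le\Lambda.
\end{equation}
Then
$$C^{-1}\omega\le\omega_u\le C\omega,\qquad\|u\|_{C^k(X)}\le C_k\quad\text{for all }k,$$
where the constants depend only on $n$, $\Lambda$, $k$ and the $A_j$.
\end{thm}

No sign condition on $a$, $\theta$ or the Levi form is needed here.

Lastly, the two restrictions in Theorem \ref{main} cannot be dropped, even for the Euclidean metric, for which $\kappa=0$.

\begin{prop}\label{sharp}
Let $\omega=\ddb|z|^2$ on $\C^n$ and let $s$, $\psi$ be constants.

a) If $s>0$ and $\psi=0$, then \eqref{DP} has no solution in $\overline B_R$ for large $R$.

b) If $s\le0$ and $\psi$ is large, then \eqref{DP} has no solution in $\{1\le|z|\le2\}$.
\end{prop}

Our solutions come from a degree argument, and we make no claim about their uniqueness.

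\section{The Aubin-Yau inequality and other tools}\label{tools}

We denote by $g_{i\bar j}=\omega_{i\bar j}+u_{i\bar j}$ the coefficients of $\omega_u$, and we set
$$T:=\tr_\omega\omega_u,\qquad\tau:=\tr_u\omega,\qquad\Delta v:=\tr_\omega(\ddb v).$$
Then $L_uu=n-\tau$ and $\Delta u=T-n$. For real functions $v$, $w$ we write
$$\ip{\nabla v}{\nabla w}=\re\,(g^{i\bar j}v_iw_{\bar j}),\qquad\ip{Dv}{Dw}=\re\,(\omega^{i\bar j}v_iw_{\bar j}).$$
The corresponding norms satisfy
\begin{equation}\label{norms}
|Dv|^2\le T|\nabla v|^2,\qquad|\nabla v|^2\le\tau|Dv|^2.
\end{equation}
Since $\omega_u$ is K\"ahler, $\int vL_uw\,\omega_u^n=-\int\ip{\nabla v}{\nabla w}\,\omega_u^n$ for Lipschitz $v$ vanishing on $\p X$. The same formula holds for $\Delta$, $D$ and $\omega^n$.

The first tool is the pointwise inequality of Aubin \cite{A} and Yau \cite{Y}.

\begin{lem}[Aubin, Yau]\label{AY}
Assume $\omega_u^n=e^F\omega^n$. At a given point take normal coordinates for $\omega$ in which $g_{i\bar j}=\lambda_i\delta_{ij}$, and let
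$$Q:=\sum_{i,j,k}\frac{|\p_kg_{i\bar j}|^2}{\lambda_i\lambda_j}.$$
Then, with $C$ depending only on $n$ and a bound for the curvature of $\omega$,
$$L_uT\ge Q+\Delta F-C\tau T,\qquad L_u\log T\ge\frac{\Delta F}{T}-C\tau.$$
\end{lem}

The second is the $C^{2,\alpha}$ estimate for concave equations. See \cite[Chapter 8]{CaC} for interior points and \cite[Theorems 1.2 and 1.4]{SS} for boundary points.

\begin{thm}\label{EK}
Let $\Omega=\{\rho>0\}\cap B_1\subset\R^N$, with $\rho\in C^3(\overline B_1)$ and $\rho+|D\rho|\ge c>0$ in $\Omega$. Let $\mathcal G$ be concave and uniformly elliptic with $\mathcal G(0)=0$. Assume that $U\in C^2(\overline\Omega)$ satisfies
$$\mathcal G(D^2U)=f\quad\text{in }\Omega,\qquad U=\varphi\quad\text{on }\p\Omega\cap B_1.$$
Then $\|U\|_{C^{2,\alpha}(\Omega\cap B_{1/2})}\le C$, where $\alpha\in(0,1)$ and $C$ depend only on $N$, $c$, the ellipticity constants, $\|\rho\|_{C^3}$, $\|\varphi\|_{C^3}$, $\|f\|_{C^{0,1}}$ and $\|U\|_{L^\infty}$.
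\end{thm}

The third is the homotopy invariance of Smale's degree modulo 2 \cite{Sm}. It is applied in a small neighborhood of the set $\Sigma$ below, on which the map is proper.

\begin{thm}[Smale]\label{degree}
Let $E_1$, $E_2$ be Banach spaces and let $O\subset E_1$ be open. Let $\mathcal P:[0,1]\times O\to E_2$ be a smooth map whose derivative $D_u\mathcal P(t,u)$ is Fredholm of index zero. Let $\Sigma$ be a compact, relatively open subset of $\mathcal P^{-1}(0)$. If $\Sigma\cap\{t=0\}$ is a single point, at which $D_u\mathcal P$ is invertible, then $\Sigma$ meets $\{t=1\}$.
\end{thm}

\section{Boundary behavior of the volume ratio}\label{bdr-sec}

In Sections \ref{bdr-sec}--\ref{est-sec} the pair $(u,F)$ satisfies the hypotheses of Theorem \ref{main-est}. Positive constants that depend only on $n$, $\Lambda$ and the $A_j$ are called {\it universal}. The letters $c$, $C$ stand for such constants, not necessarily the same at each occurrence.

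\begin{lem}\label{basic}
We have $|F|\le C$ and
\begin{equation}\label{traces}
c\le T\le C\tau^{n-1},\qquad c\le\tau\le CT^{n-1},\qquad|L_uF|\le C\tau.
\end{equation}
\end{lem}

\begin{proof}
Choose a universal $K\ge1$ with $\theta\le(K-1)\omega$. Then $L_u(F+Ku)\le C-\tau$. At an interior minimum of $F+Ku$ we get $ne^{-F/n}\le\tau\le C$, while $F+Ku=\psi$ on $\p X$. In view of \eqref{hyp} this gives $F\ge-C$. The product of the eigenvalues of $\omega_u$ with respect to $\omega$ is now bounded above and below, and \eqref{traces} follows.
\end{proof}

The next barrier is the complex form of the supersolution in \cite[Lemma 6.2]{LS}. Barriers of this type go back to work on the Dirichlet problem, see \cite{GS,G}. What matters for us is that no derivative of $F$ enters.

\begin{lem}[Supersolution]\label{super}
There are universal constants $\gamma$, $N$, $\delta_0$ such that
$$w:=u+\gamma\rho-N\rho^2$$
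satisfies
$$L_uw\le-\tau/4,\qquad c\rho\le w\le C\rho\qquad\text{in }X_0:=\{0\le\rho\le\delta_0\}.$$
\end{lem}

\begin{proof}
Since $|L_u\rho|\le C\tau$, we can fix $\gamma$ so that $\gamma|L_u\rho|\le\tau/4$. Let $\delta_0=\gamma/(2N)$. For large $N$ we have $|D\rho|\ge1/(2A_0)$ in $X_0$, by (ii). In $X_0$,
$$L_uw=n-\tau+(\gamma-2N\rho)L_u\rho-2N|\nabla\rho|^2\le n-\frac\tau4-\Big(\frac\tau2+2N|\nabla\rho|^2\Big).$$
The expression in parentheses is $\tr_u$ of the form $\omega/2+2N\sqrt{-1}\,\p\rho\wedge\bar\p\rho$. By the inequality of arithmetic and geometric means it is at least
$$\frac n2\,e^{-F/n}\big(1+4N|D\rho|^2\big)^{1/n},$$
which exceeds $n$ for large $N$. This proves $L_uw\le-\tau/4$.

Since $u\ge0$, we have $w\ge\gamma\rho/2$ in $X_0$. For large $N$ we also have $\Delta(\gamma\rho-N\rho^2)\le-1$ in $X_0$. As $\Delta u\ge-n$ and $u\le\Lambda$, the maximum principle gives $u\le C(\gamma\rho-N\rho^2)$ in $X_0$.
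\end{proof}

From now until the end of Section \ref{est-sec} we write
$$f:=F-\psi.$$

\begin{prop}\label{bdr-grad}
We have $|f|\le C\rho$ and $0\le u\le C\rho$ in $X$. In particular $|DF|+|Du|\le C$ on $\p X$.
\end{prop}

\begin{proof}
The function $f$ is bounded, vanishes on $\p X$, and satisfies $|L_uf|\le C\tau$. By Lemma \ref{super} and the maximum principle, $|f|\le Cw\le C\rho$ in $X_0$. Also $u\le w$ there. Outside $X_0$ both bounds are trivial.
\end{proof}

The bound for $Du$ extends to the interior by the computation of Chen and Cheng \cite{CC1}, which builds on \cite{B2}. We reproduce it for the reader's convenience.

\begin{lem}\label{grad}
We have $|Du|\le C$ in $X$.
\end{lem}

\begin{proof}
Let $P=|Du|^2$ and $E=-F+\frac12(K+\Lambda-u)^2$, with $K$ to be chosen. We compute in the coordinates of Lemma \ref{AY}. Differentiating the Monge-Amp\`ere equation gives $\sum_iu_{i\bar ik}/\lambda_i=F_k$. Hence
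$$L_uP\ge\sum_{i,k}\frac{|u_{ki}|^2}{\lambda_i}+2\ip{DF}{Du}-C\tau P,\qquad P_i=\sum_ku_{ki}u_{\bar k}+(\lambda_i-1)u_i.$$
It follows that
\begin{align*}
e^{-E}L_u\big(e^E(P+1)\big)&=L_uP+2\ip{\nabla E}{\nabla P}+(P+1)\big(L_uE+|\nabla E|^2\big)\\
&\ge\sum_{i,k}\frac{|u_{ki}+E_iu_k|^2}{\lambda_i}+2\ip{D(E+F)}{Du}\\
&\qquad+|\nabla E|^2-2\ip{\nabla E}{\nabla u}+(P+1)L_uE-C\tau P.
\end{align*}
Denoting by $C_K$ constants that depend also on $K$, we have
$$2\ip{D(E+F)}{Du}\ge-C_KP,\qquad|\nabla E|^2-2\ip{\nabla E}{\nabla u}\ge-|\nabla u|^2\ge-\tau P,$$
$$L_uE\ge(K-C)\tau+|\nabla u|^2-C_K.$$
Thus, for a large universal $K$,
$$e^{-E}L_u\big(e^E(P+1)\big)\ge(P+1)\big(\tau+|\nabla u|^2-C\big).$$
At an interior maximum of $e^E(P+1)$ we obtain $\tau+|\nabla u|^2\le C$, and then $P\le C$ by \eqref{norms} and \eqref{traces}. At a boundary maximum we use Proposition \ref{bdr-grad}. Since $E$ is bounded, the lemma follows.
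\end{proof}

\section{Second derivatives on the boundary}\label{second-sec}

On $\p X$ we have $du=\beta\,d\rho$ for a smooth function $\beta:\p X\to[0,C]$. The quantity to be estimated is
$$m:=1+\max_{\p X}|d\beta|_\omega.$$

Fix $p\in\p X$ and use the chart centered at $p$. We denote the real coordinates by $x_1,\dots,x_{2n}$, with
$$z_n=x+\sqrt{-1}\,y,\qquad x=x_{2n},\quad y=x_{2n-1}.$$
After a unitary rotation, $d\rho(0)$ is a positive multiple of $dx$. Choose a universal $\delta_1<1$ such that $\rho_x\ge c$ in $B_{\delta_1}$, $X\cap B_{\delta_1}\subset X_0$, and $\p X\cap B_{\delta_1}$ lies in a graph in the $x$ direction with universal bounds. Since $u_{x_l}=\beta\rho_{x_l}$ on $\p X$,
\begin{equation}\label{osc}
|u_{x_l}-u_{x_l}(0)|\le Cm|z|\quad\text{on }\p X\cap B_{\delta_1},\qquad 1\le l\le2n.
\end{equation}
Differentiating $\log\det(\omega_{i\bar j}+u_{i\bar j})=F+\log\det(\omega_{i\bar j})$ we find
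\begin{equation}\label{diff}
|L_uu_{x_l}|\le C(\tau+|DF|).
\end{equation}

We have no bound for $DF$ in the interior. The next lemma, which is the key step, shows that this term can be allowed on the right hand side.

\begin{lem}\label{key}
Let $\delta\le\delta_1$, and let $v$ be a smooth function in $X\cap\overline B_\delta$ with
$$v\le1,\qquad L_uv\ge-\tau-|DF|,\qquad v(0)=0,\qquad v\le|z|^2\ \text{ on }\p X\cap B_\delta.$$
Then, with $C$ universal and independent of $\delta$,
$$v_x(0)\le C\big(\delta^{-2}+\delta^{1/2}m\big).$$
\end{lem}

\begin{proof}
Let $Y=\sum_l(u_{x_l}-u_{x_l}(0))^2$. The derivatives $u_{\bar k}$ are linear combinations of the $u_{x_l}$, and $u_{i\bar k}=g_{i\bar k}-\omega_{i\bar k}$. Therefore
$$\sum_l|\nabla u_{x_l}|^2\ge\sum_kg^{i\bar j}u_{i\bar k}u_{k\bar j}\ge\sum_k(g_{k\bar k}-2\omega_{k\bar k})\ge cT-C.$$
Together with \eqref{diff} and Lemma \ref{grad} this gives
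$$L_uY\ge cT-C(\tau+|DF|).$$
By Proposition \ref{bdr-grad} we have $|f|\le C\delta$ in $X\cap B_\delta$. Hence, by \eqref{norms} and Lemma \ref{super},
\begin{equation}\label{small}
L_u(f^2)\ge\frac{2|Df|^2}{T}-C\delta\tau,\qquad f^2\le C\delta w.
\end{equation}

Set
$$\tilde v:=v+\eps Y+\frac K\eps f^2,\qquad\eps:=\frac{\delta^{1/2}}{m},\qquad R:=\delta^{-2}+\delta^{1/2}m.$$
Note that $\eps\le1$ and $\delta/\eps=\eps m^2=\delta^{1/2}m$. Using $|DF|\le|Df|+C\tau$ we obtain
$$L_u\tilde v\ge c\,\eps T+\frac{2K|Df|^2}{\eps T}-C|Df|-C\Big(1+\frac{K\delta}\eps\Big)\tau.$$
The first two terms add up to at least $2(2cK)^{1/2}|Df|$. So we can fix a universal $K$ for which
$$L_u\tilde v\ge-CR\tau\quad\text{in }X\cap B_\delta.$$

On $\p X\cap B_\delta$ we have $f=0$, and \eqref{osc} gives
$$\tilde v\le(1+C\eps m^2)|z|^2\le CR|z|^2.$$
On $X\cap\p B_\delta$, Lemma \ref{grad} and \eqref{small} give
$$\tilde v\le C+C\frac\delta\eps\,w\le CR\,(|z|^2+w).$$
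Now $L_u|z|^2\le C\tau$, $L_uw\le-\tau/4$ and $w\ge0$. Choosing first $C_1$ and then $C_2$ large and universal, we conclude from the maximum principle that
$$\tilde v\le R\,(C_1|z|^2+C_2w)\quad\text{in }X\cap B_\delta.$$
Since $v\le\tilde v$, $v(0)=0$ and $w\le C\rho$, it follows that $v_x(0)\le CR$.
\end{proof}

We apply Lemma \ref{key} to two classical test functions. The first is taken from \cite{CKNS}.

\begin{prop}\label{mixed}
We have $m\le C$. At every $p\in\p X$, all second derivatives of $u$ other than $u_{xx}$ are universally bounded.
\end{prop}

\begin{proof}
For $k,l<2n$, differentiating $u=0$ along $\p X$ gives $u_{x_kx_l}(0)=\beta(0)\rho_{x_kx_l}(0)$, which is bounded.

Fix $l<2n$ and let $b=\rho_{x_l}/\rho_x$. The function $u_{x_l}-bu_x$ vanishes on $\p X$. By \eqref{diff} and Lemma \ref{grad},
$$|L_u(u_{x_l}-bu_x)|\le C(\tau+|DF|)+2|\ip{\nabla b}{\nabla u_x}|.$$
We write $u_x=2u_n+\sqrt{-1}\,u_y$ and use $g^{i\bar j}b_iu_{n\bar j}=b_n-g^{i\bar j}b_i\,\omega_{n\bar j}$. This gives
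$$2|\ip{\nabla b}{\nabla u_x}|\le C\tau+C\tau^{1/2}|\nabla u_y|\le C\tau+|\nabla u_y|^2.$$
On the other hand,
$$L_u(u_y^2)\ge2|\nabla u_y|^2-C(\tau+|DF|),$$
and $|u_y|=\beta|\rho_y|\le C|z|$ on $\p X$. Thus a small universal multiple of
$$\pm(u_{x_l}-bu_x)+u_y^2$$
satisfies the hypotheses of Lemma \ref{key} for every $\delta\le\delta_1$. Since $b(0)=u_y(0)=0$, we obtain
\begin{equation}\label{mix}
|u_{x_lx}(0)|\le C\big(\delta^{-2}+\delta^{1/2}m\big).
\end{equation}
Because $\beta=u_x/\rho_x$ on $\p X$, the same bound holds for $|d\beta(p)|$. As $p$ is arbitrary,
$$m\le C\big(\delta^{-2}+\delta^{1/2}m\big).$$
A small universal $\delta$ gives $m\le C$, and then \eqref{mix} bounds the mixed derivatives.
\end{proof}

The second test function comes from the argument of Trudinger \cite{T} and Guan \cite{G} for the double normal derivative.

\begin{prop}\label{bdr-C2}
We have $T+\tau+|\nabla F|\le C$ on $\p X$.
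\end{prop}

\begin{proof}
Let $\lambda$ be the minimum of $g_{i\bar j}\xi^i\bar\xi^j$ over all points of $\p X$ and all $\omega$-unit $(1,0)$-vectors $\xi$ with $\p\rho(\xi)=0$. We claim that $\lambda\ge c$. We may assume that $\lambda\le1/2$ and that the minimum is attained at $p$.

Extend a minimizing vector to an $\omega$-unit field $\xi$ near $p$, with $\p\rho(\xi)=0$ and with universal bounds on its derivatives. Let $\ell=-\rho_{i\bar j}\xi^i\bar\xi^j/\rho_x$. On $\p X$ we have $u_{i\bar j}\xi^i\bar\xi^j=\beta\rho_{i\bar j}\xi^i\bar\xi^j$, so
$$1-\ell u_x=g_{i\bar j}\xi^i\bar\xi^j\ge\lambda,$$
with equality at $0$. Since $0\le u_x(0)\le C$, we get $\ell(0)\ge c$. Hence $\ell\ge c/2$ in $B_\delta$ for a universal $\delta\le\delta_1$. The function
$$u_x-\frac{1-\lambda}{\ell}$$
is nonpositive on $\p X\cap B_\delta$ and vanishes at $0$. By \eqref{diff}, Lemma \ref{key} applies to a small universal multiple of it. Since $m\le C$, we find $u_{xx}(0)\le C$. Proposition \ref{mixed} now gives $T(p)\le C$, hence $\tau(p)\le C$ and $\lambda\ge1/\tau(p)\ge c$. This proves the claim.

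At an arbitrary $p\in\p X$ the block $g'=(g_{i\bar j})_{i,j<n}$ therefore satisfies $cI\le g'\le CI$, and $|g_{i\bar n}|\le C$ for $i<n$. Consequently
$$g_{n\bar n}\le\frac{\det(g_{i\bar j})}{\det g'}+C\le C.$$
This bounds $T$ and $\tau$. The bound for $|\nabla F|$ follows from \eqref{norms} and Proposition \ref{bdr-grad}.
\end{proof}

\section{Proof of Theorem \ref{main-est}}\label{est-sec}

The quantities $V$ and $W$ below, and the cancellations they produce, are due to Chen and Cheng \cite{CC1}. We add a truncation, to avoid boundary terms with third derivatives of $u$, and a weight, to make the constants independent of the size of $X$.

\begin{prop}\label{Lq}
For each $q\ge1$ and each chart as in (i),
$$\int_{X\cap B_1}\big(T^q+|\nabla F|^2\big)\,\omega^n\le C_q,$$
where $C_q$ depends only on $q$ and universal constants.
\end{prop}

\begin{proof}
Let $p$ be the center of the chart and $\phi=e^{-A_0\,\mathrm{dist}(p,\cdot)}$. Then $|D\phi|\le C\phi$ and $|\nabla\phi|^2\le C\tau\phi^2$ almost everywhere. Integrals are taken with respect to $\omega_u^n$ unless indicated otherwise. Since $f=0$ on $\p X$,
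$$\int|\nabla f|^2\phi=-\int f\phi\,L_uf-\int f\ip{\nabla f}{\nabla\phi}\le C\int\tau\phi+\frac12\int|\nabla f|^2\phi,$$
and so
\begin{equation}\label{energy}
\int|\nabla F|^2\phi\le C\int\tau\phi.
\end{equation}

For a large universal $K$, to be fixed below, define
$$V:=e^{-(q+1)(F+Ku)}T,\qquad v:=\log V,\qquad H:=qF+(q+1)Ku.$$
Then
\begin{equation}\label{measure}
V\omega_u^n=Te^{-H}\omega^n,\qquad\Delta F\ge\frac1q\,\Delta H-2KT.
\end{equation}
Lemma \ref{AY} and the inequality $L_u(F+Ku)\le Kn-(K-C)\tau$ give, for large $K$,
\begin{equation}\label{Lv}
L_uv\ge\frac{\Delta H}{qT}+K\tau-C_q.
\end{equation}

By Proposition \ref{bdr-C2} there is a constant $V_0=C_q$ with $V\le V_0$ on $\p X$. Let
$$\zeta:=(V^q-V_0^q)^+,\qquad J:=q\int_{\{V>V_0\}}V^{q+1}|\nabla v|^2\phi.$$
We multiply \eqref{Lv} by $\zeta V\phi$, which vanishes on $\p X$, and integrate. The left hand side is
$$\int\zeta V\phi\,L_uv=-J-\int\zeta V\big(\phi|\nabla v|^2+\ip{\nabla v}{\nabla\phi}\big)\le-J+C\int\zeta V\tau\phi,$$
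where $C$ does not depend on $K$ or $q$. By \eqref{measure}, the first term on the right hand side is
\begin{align*}
\frac1q\int\zeta\phi\,e^{-H}\Delta H\,\omega^n
&=\frac1q\int_{\{V>V_0\}}\Big(\zeta\phi|DH|^2-qV^q\phi\ip{Dv}{DH}-\zeta\ip{D\phi}{DH}\Big)e^{-H}\omega^n\\
&\ge\frac1q\int_{\{V>V_0\}}\Big[\Big(\frac\zeta2-\frac{V^q}4\Big)|DH|^2-q^2V^q|Dv|^2-C\zeta\Big]\phi\,e^{-H}\omega^n.
\end{align*}
By \eqref{norms} and \eqref{measure}, the term with $|Dv|^2$ contributes at least $-J$, and the last term at least $-C\int\zeta V\phi$. The coefficient of $|DH|^2$ is negative only where $V^q<2V_0^q$. There $T\le C_q$, and so $|DH|^2\le C_q(|\nabla F|^2+1)$.

The two terms $-J$ cancel. Using \eqref{energy} we arrive at
$$(K-C)\int\zeta V\tau\phi\le C_q\int(\zeta V+\tau)\phi,$$
and we fix $K\ge C+1$. By \eqref{traces}, both $\tau$ and $\zeta V$ tend to infinity with $T$. Hence $C_q(\zeta V+\tau)\le\frac12\zeta V\tau+C_q'$ pointwise, and (iii) gives $\int\zeta V\tau\phi\le C_q$. Thus $\int T^q\phi\le C_q$ for all $q$. The case $q=n-1$ bounds the right hand side of \eqref{energy}. Since $\phi\ge c$ in $B_1$, the proof is complete.
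\end{proof}

\begin{lem}\label{bochner}
Let $W=e^{F/2}|\nabla F|^2$ and $Z=W+T$. Then
$$L_uZ\ge-C(T+\tau^3)Z.$$
\end{lem}

\begin{proof}
We use covariant derivatives of $\omega_u$ in an $\omega_u$-unitary frame, and sum over repeated indices. Let $R_{i\bar j}$ be the components of $\Ric(\omega)$. Since $\Ric(\omega_u)=\Ric(\omega)-\ddb F$, the Bochner formula reads
$$L_u|\nabla F|^2=|F_{ij}|^2+|F_{i\bar j}|^2+2\ip{\nabla L_uF}{\nabla F}+(R_{i\bar j}-F_{i\bar j})F_{\bar i}F_j.$$
Moreover,
$$\ip{\nabla F}{\nabla|\nabla F|^2}=\re(F_{ij}F_{\bar i}F_{\bar j})+F_{i\bar j}F_{\bar i}F_j.$$
Therefore
\begin{align*}
e^{-F/2}L_uW&=L_u|\nabla F|^2+\ip{\nabla F}{\nabla|\nabla F|^2}+\tfrac12|\nabla F|^2L_uF+\tfrac14|\nabla F|^4\\
&\ge\big|F_{ij}+\tfrac12F_iF_j\big|^2+|F_{i\bar j}|^2-2|\nabla L_uF||\nabla F|-C\tau|\nabla F|^2.
\end{align*}
We differentiate $L_uF=a+\tr_u\theta$ in the coordinates of Lemma \ref{AY}. The Cauchy-Schwarz inequality gives $|DL_uF|\le C\tau(1+Q^{1/2})$, so
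$$|\nabla L_uF|\le C\tau^{3/2}(1+Q^{1/2}).$$
If $\sigma$ denotes the $\omega_u$-norm of $(F_{i\bar j})$, then $|\Delta F|\le T\sigma$. Adding the first inequality of Lemma \ref{AY} we obtain
$$L_uZ\ge(c\sigma^2-T\sigma)+\big(Q-C\tau^{3/2}(1+Q^{1/2})|\nabla F|\big)-C\tau Z.$$
The first bracket is at least $-CT^2$, and the second is at least $-C\tau^3W-C$. The lemma follows since $T,\tau\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-est}]
We bound $Z$ with the Alexandrov maximum principle, in the manner of B\l ocki \cite{B1}. Let $Z_0=Z(p)$ be the maximum of $Z$. By Proposition \ref{bdr-C2} we may assume that $Z\le Z_0/2$ on $\p X$. In the chart centered at $p$, the function
$$\tilde Z:=Z-\frac{Z_0}2(1+|z|^2)$$
is nonpositive on $\p(X\cap B_1)$, and $\tilde Z(0)=Z_0/2$. By Lemma \ref{bochner},
$$L_u\tilde Z\ge-C(T+\tau^3)Z_0.$$
On $E:=\{\tilde Z>0\}$ we have $Z\ge Z_0/2$, so Proposition \ref{Lq} gives $|E|\le C/Z_0$. The real coefficient matrix of $L_u$ has determinant $c(n)(\det g_{i\bar j})^{-2}\ge c$. Hence \cite[Theorem 9.1]{GT}, H\"older's inequality and Proposition \ref{Lq} yield
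$$\frac{Z_0}2\le CZ_0\,\|T+\tau^3\|_{L^{2n}(E)}\le CZ_0\,|E|^{\frac1{4n}}\le CZ_0^{1-\frac1{4n}}.$$
Thus $Z_0\le C$, which means that
$$C^{-1}\omega\le\omega_u\le C\omega,\qquad|DF|\le C\qquad\text{in }X.$$

In each chart write $\omega=\ddb\varphi$ on $B_{3/4}$, with universal bounds on the derivatives of $\varphi$, and let $U=\varphi+u$. As in \cite{W}, we view the Monge-Amp\`ere equation as a real uniformly elliptic equation. For a large universal $C$,
$$\inf\Big\{\tfrac1n\,b^{i\bar j}U_{i\bar j}:\ \det b=1,\ C^{-1}I\le b\le CI\Big\}=(\det U_{i\bar j})^{1/n}=(e^F\det\omega_{i\bar j})^{1/n},$$
where $b$ ranges over Hermitian matrices. The left hand side is concave and uniformly elliptic in the real Hessian of $U$, and the right hand side is Lipschitz. Theorem \ref{EK} gives $\|u\|_{C^{2,\alpha}(X)}\le C$.

Now $L_u$ has $C^\alpha$ coefficients, so the Schauder estimates bound $F$ in $C^{2,\alpha}$. Differentiating the Monge-Amp\`ere equation then bounds $u$ in $C^{4,\alpha}$, see \cite[Chapters 6 and 17]{GT}. Repeating these two steps gives all higher derivatives.
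\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{main-psc}}\label{exist-sec}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $u\equiv0$ is not a solution of \eqref{DP}. Fix $\alpha\in(0,1)$. Let $E_1$ be the space of functions in $C^{4,\alpha}(X)$ that vanish on $\p X$, and let $O=\{u\in E_1:\omega_u>0\}$. With $F=\log(\omega_u^n/\omega^n)$, define
$$\mathcal P(t,u):=\Big(L_uF-t\big(\tr_u\Ric(\omega)-s\big),\ (F-t\psi)|_{\p X}\Big)\in C^\alpha(X)\times C^{2,\alpha}(\p X).$$
The zeros of $\mathcal P$ are smooth, by the bootstrap argument at the end of Section \ref{est-sec}. Those with $t=1$ solve \eqref{DP}. The derivative of $\mathcal P$ has the form
$$D_u\mathcal P\,v=\big(L_uL_uv+b^{i\bar j}v_{i\bar j},\ L_uv|_{\p X}\big),\qquad b^{i\bar j}\in C^\alpha.$$
The term with $b$ is a compact operator. Without it the map is invertible, as one sees by solving two linear Dirichlet problems. So $D_u\mathcal P$ is Fredholm of index zero, and it is invertible at $(0,0)$, where $b=0$. We show that Theorem \ref{degree} applies to
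$$\Sigma:=\{(t,u):\ \mathcal P(t,u)=0,\ u\ge0\}.$$

Write $\mu=e^h\omega^n$, so that $h\le0$. If $\mathcal P(t,u)=0$, then
\begin{equation}\label{G}
G:=F-t(h-\kappa u)\quad\text{satisfies}\quad L_uG=t\big(n\kappa-s+\tr_u(\Ric(\mu)-\kappa\omega)\big)\ge0.
\end{equation}
On $\p X$ we have $G=t(\psi-h)\le0$. Hence $G\le0$ in $X$. The inequality $1-1/\lambda\le\log\lambda$, applied to the eigenvalues of $\omega_u$, gives $L_uu\le F$. Thus
\begin{equation}\label{sign}
L_uu\le F\le-t\kappa u.
\end{equation}

{\it The set $\Sigma$ is compact.} Since $\Delta u\ge-n$ and $u=0$ on $\p X$, all zeros of $\mathcal P$ satisfy a uniform upper bound for $u$. On $\Sigma$ we then have $F\le|\kappa|u\le C$ by \eqref{sign}, and compactness follows from Theorem \ref{main-est}.

{\it The set $\Sigma\cap\{t=0\}$ is the point $(0,0)$.} If $t=0$, then $F=0$ by the maximum principle. Hence $L_uu\le0\le\Delta u$, and so $u=0$.

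{\it The set $\Sigma$ is relatively open in $\mathcal P^{-1}(0)$.} If $\kappa\le0$, then \eqref{sign} and the maximum principle show that $\Sigma=\mathcal P^{-1}(0)$. Let $\kappa>0$ and $(t,u)\in\Sigma$, so that $L_uu\le0$. If $u\not\equiv0$, the strong maximum principle and the Hopf lemma give $u\ge c\rho$ for some $c>0$. Then all functions near $u$ in $E_1$ are nonnegative.

If $u\equiv0$, then $t=0$, for otherwise $u\equiv0$ would solve \eqref{DP}. Let $v\ge1$ satisfy $\Delta v=-1$ in $X$ and $v=1$ on $\p X$. For $(t',u')$ near $(0,0)$ we have $(L_{u'}+t'\kappa)v<0$, so the operator $L_{u'}+t'\kappa$ obeys the maximum principle. If $\mathcal P(t',u')=0$, then \eqref{sign} gives $u'\ge0$.

By Theorem \ref{degree}, $\Sigma$ contains a point with $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-psc}]
a) We change the background metric so that Theorem \ref{main} applies. Near $\p X$ the Levi forms of the level sets of $\rho$ are bounded below by $-C\rho$. Splitting a $(1,0)$-vector $\xi$ into its component in $\ker\p\rho$ and a normal component, we find
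$$-\rho_{i\bar j}\xi^i\bar\xi^j\ge-C\rho|\xi|^2-C|\xi||\p\rho(\xi)|.$$
Away from $\p X$ this inequality is trivial. It follows that there is $\eta_0>0$ such that, for $0<\eta\le\eta_0$ and $\eps\ge0$,
\begin{equation}\label{log}
\omega-\eta\,\ddb\log(\rho+\eps)\ge\frac\omega2+\frac\eta2\,\frac{\sqrt{-1}\,\p\rho\wedge\bar\p\rho}{(\rho+\eps)^2}
\end{equation}
in the interior of $X$. For $\eps>0$ and $b=\max\psi$, set
$$\underline u:=-\eta_0\log(1+\rho/\eps),\qquad\omega':=\omega_{\underline u},\qquad\mu:=e^{b-\kappa\underline u}\omega^n=e^b(1+\rho/\eps)^{\kappa\eta_0}\omega^n.$$
Then $\Ric(\mu)=\Ric(\omega)+\kappa\ddb\underline u\ge\kappa\omega'$, and $e^\psi\omega^n\le\mu$ on $\p X$. By \eqref{log},
$$(\omega')^n\ge2^{-n}\Big(1+\frac{\eta_0|D\rho|^2}{(\rho+\eps)^2}\Big)\omega^n.$$
Choose $\delta>0$ so that the right hand side is at least $e^b\omega^n$ whenever $\rho,\eps\le\delta$. Since $\kappa<0$, we can then choose $\eps\le\delta$ so that $\mu\le2^{-n}\omega^n$ in $\{\rho\ge\delta\}$. Thus $\mu\le(\omega')^n$ in all of $X$.

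We apply Theorem \ref{main} to $\omega'$ and $\mu$, with boundary volume form $e^\psi\omega^n$, and obtain a solution $u'$. Then $\underline u+u'$ solves \eqref{DP}.

b) Choose $\rho$ so that $-\rho$ is strictly plurisubharmonic near $\overline\Omega$, and extend $\varphi$ smoothly. For large $K$, Theorem \ref{main} applies with
$$\omega=\ddb(\varphi-K\rho),\qquad\mu=e^{\max\psi}(\ddb|z|^2)^n,\qquad\kappa=0,$$
and with boundary volume form $e^\psi(\ddb|z|^2)^n$. We take $U=\varphi-K\rho+u$.
\end{proof}

\section{Proof of Theorem \ref{main-complete}}\label{complete-sec}

This final section contains the construction of complete metrics, followed by the examples of Proposition \ref{sharp}.

\begin{proof}[Proof of Theorem \ref{main-complete}]
Choose $\rho$ and $\delta_0>0$ so that $-\rho$ is strictly plurisubharmonic and has no critical points in $\{0\le\rho\le\delta_0\}$. For $s<0$ let
$$\kappa:=\frac sn,\qquad\eta:=\frac{n+1}{|\kappa|},\qquad\chi:=\Ric(\omega)-\kappa\omega.$$
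We pick $s_0$ so that $\chi\ge0$ and $\eta\le\eta_0$ for $s\le s_0$, and we fix such an $s$. By \eqref{log},
$$\hat\omega:=\omega-\eta\,\ddb\log\rho$$
is a complete K\"ahler metric on the interior of $X$. For any $c_0>0$, the volume form $\mu:=c_0\,\rho^{-n-1}\omega^n$ satisfies
$$\Ric(\mu)-\kappa\hat\omega=\chi\ge0.$$

We recall from \cite{CY} why $\hat\omega$ has bounded geometry. Let $p$ be a point at which $r=\rho(p)$ is small. At a nearest boundary point there are holomorphic coordinates, with uniform bounds, in which
$$\rho=\re z_n-|z'|^2+O(|z_n||z|+|z|^3).$$
After the dilation $z'=r^{1/2}\zeta'$, $z_n=r\zeta_n$, the point $p$ stays in a bounded set. On bounded sets and in every $C^k$ norm,
$$\rho/r=\re\zeta_n-|\zeta'|^2+O(r^{1/2}),\qquad\omega=O(r).$$
Moreover, the density of $r^{-n-1}\omega^n$ is bounded above and below and has bounded derivatives.

So a ball of fixed radius around $\zeta(p)$ is a chart in which $\hat\omega$ is uniformly positive, and in which $\hat\omega$, $\log(\rho/r)$ and $h:=\log(\mu/\hat\omega^n)$ are bounded in every $C^k$. Also $|\p\log\rho|_{\hat\omega}\ge c$ near $\p X$. We choose $c_0$ so that $h\le0$.

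For small $\eps$ we apply Theorem \ref{main} on $X_\eps:=\{\rho\ge\eps\}$, with background metric $\hat\omega$ and with $\psi=h$. Let $u=u_\eps\ge0$ be the solution. In the rest of the proof $\omega_u$, $F$, $T$, $\tau$ and $\Delta$ refer to $\hat\omega$, and all constants are independent of $\eps$. By \eqref{G}, the function $G=F-h-|\kappa|u$ satisfies
$$L_uG=\tr_u\chi,\quad G\le0\quad\text{in }X_\eps,\qquad G=0\quad\text{on }\p X_\eps.$$
We claim that $\Lambda:=\max u$ is bounded.

First, choose $K\ge|\kappa|$ with $\chi\le(K-1)\hat\omega$. Then $L_u(G+Ku)\le Kn-\tau$. At an interior minimum of $G+Ku$ we get $\tau\le C$, so $F\ge-C$ and $G+Ku\ge F-h\ge-C$. Therefore
$$G\ge-C(1+\Lambda)\quad\text{in }X_\eps.$$

Next, $\chi$ is smooth up to $\p X$, so $\chi\le-C\ddb\rho$ in $\{0\le\rho\le\delta_0\}$. For a large constant $C_1$, the function $G+C_1(1+\Lambda)\rho$ is thus a supersolution of $L_u$ in $\{\eps\le\rho\le\delta_0\}$ with nonnegative boundary values. Hence it is nonnegative. This gives $\delta\in(0,\delta_0)$, independent of $\eps$, such that
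\begin{equation}\label{collar}
G\ge-\frac{|\kappa|}2(1+\Lambda)\quad\text{in }\{\eps\le\rho\le\delta\}.
\end{equation}

Finally, fix a smooth function $v$ with compact support in $\{\rho>\delta/2\}$ and with $\Delta v=n$ in $\{\rho\ge\delta\}$. It is obtained by solving a Dirichlet problem in $\{\rho\ge\delta/2\}$ and cutting off. Let $\eps<\delta/2$. At an interior maximum of $u+v$ we have $\omega_u\le\hat\omega-\ddb v$. Taking the trace gives $0<T\le n-\Delta v$, so this point lies in $\{\rho<\delta\}$. Also $F\le C$ there, and \eqref{collar} yields
$$|\kappa|u=F-h-G\le C+\frac{|\kappa|}2\Lambda.$$
At a boundary maximum $u=0$. In both cases $\Lambda\le\Lambda/2+C$, which proves the claim.

We now have $0\le u\le C$ and $F\le|\kappa|u\le C$. Conditions (i) and (ii) hold uniformly in $\eps$ for the data $a=-s$, $\theta=\Ric(\hat\omega)$, $\psi=h$ and the defining function $1-\eps/\rho$ of $X_\eps$. Condition (iii) holds because $\hat\omega$ is complete with bounded curvature, so the volumes of its balls grow at most exponentially.

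By Theorem \ref{main-est}, a subsequence of $u_\eps$ converges smoothly on compact sets to a function $u$ with bounded derivatives of all orders in the charts above, and
$$C^{-1}\hat\omega\le\hat\omega+\ddb u\le C\hat\omega.$$
The limit metric is complete, has bounded curvature, and has scalar curvature $s$. We take $\Phi=u-\eta\log\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $u$ be a solution, and denote by $\Delta_0=4\Delta$ the Euclidean Laplacian.

a) The function $U=|z|^2-R^2+u$ is negative in $B_R$ and vanishes on $\p B_R$. Since $L_uU=n$ and $L_uF=-s$, the maximum principle gives $F=-sU/n$. Hence
$$\Delta_0U\ge4ne^{F/n}\ge4F=-\frac{4s}n\,U.$$
Testing with the first Dirichlet eigenfunction shows that the first eigenvalue of $B_R$ is at least $4s/n$. This fails for large $R$.

b) Let $U=|z|^2+u$, and let $\overline U$ denote its mean over spheres centered at $0$. Write $dd^c=\ddb$. Since $n\ge2$, Stokes' theorem on the sphere gives
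$$\int_{|z|=r}d^cU\wedge\omega^{n-1}=\int_{|z|=r}d^c|z|^2\wedge dd^cU\wedge\omega^{n-2}\ge0.$$
Thus $\overline U$ is nondecreasing in $r$, and $1\le\overline U\le4$.

We have $L_u(F+sU/n)=0$, so the maximum principle gives $F\ge\psi-|s|(4-U)/n$. The spherical means of $F$ are therefore at least $\psi-3|s|/n$. From $\Delta_0U\ge4F$ we obtain
$$\Delta_0\overline U\ge4\psi-\frac{12|s|}n\quad\text{in }\{1\le|z|\le2\}.$$
For large $\psi$ this is incompatible with $1\le\overline U\le4$.
\end{proof}

\begin{thebibliography}{CKNS}

\bibitem[A]{A} T. Aubin, \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes, {\it Bull. Sci. Math.} 102 (1978).

\bibitem[B1]{B1} Z. B\l ocki, On uniform estimate in Calabi-Yau theorem, {\it Sci. China Ser. A} 48 (2005).

\bibitem[B2]{B2} Z. B\l ocki, A gradient estimate in the Calabi-Yau theorem, {\it Math. Ann.} 344 (2009).

\bibitem[CaC]{CaC} L. Caffarelli, X. Cabr\'e, {\it Fully nonlinear elliptic equations}, AMS Colloquium Publications 43, 1995.

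\bibitem[CG]{CG} L. Caffarelli, C. Guti\'errez, Properties of the solutions of the linearized Monge-Amp\`ere equation, {\it Amer. J. Math.} 119 (1997).

\bibitem[CKNS]{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, {\it Comm. Pure Appl. Math.} 38 (1985).

\bibitem[CW]{CW} A. Chau, B. Weinkove, Monge-Amp\`ere functionals and the second boundary value problem, {\it Math. Res. Lett.} 22 (2015).

\bibitem[CC1]{CC1} X. X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (I): A priori estimates, {\it J. Amer. Math. Soc.} 34 (2021).

\bibitem[CC2]{CC2} X. X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (II): Existence results, {\it J. Amer. Math. Soc.} 34 (2021).

\bibitem[CY]{CY} S.-Y. Cheng, S.-T. Yau, On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation, {\it Comm. Pure Appl. Math.} 33 (1980).

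\bibitem[D]{D} S. K. Donaldson, Boundary value problems for Yang-Mills fields, {\it J. Geom. Phys.} 8 (1992).

\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, {\it Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[G]{G} B. Guan, The Dirichlet problem for complex Monge-Amp\`ere equations and regularity of the pluri-complex Green function, {\it Comm. Anal. Geom.} 6 (1998).

\bibitem[GL]{GL} B. Guan, Q. Li, Complex Monge-Amp\`ere equations and totally real submanifolds, {\it Adv. Math.} 225 (2010).

\bibitem[GS]{GS} B. Guan, J. Spruck, Boundary-value problems on $S^n$ for surfaces of constant Gauss curvature, {\it Ann. of Math.} 138 (1993).

\bibitem[HZ]{HZ} L. Huang, X. Zhang, The Dirichlet problem for complex Monge-Amp\`ere equations with H\"older continuous right-hand sides, arXiv:2611.11173.

\bibitem[HS]{HS} A. Hwang, M. Singer, A momentum construction for circle-invariant K\"ahler metrics, {\it Trans. Amer. Math. Soc.} 354 (2002).

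\bibitem[L]{L} N. Q. Le, $W^{4,p}$ solution to the second boundary value problem of the prescribed affine mean curvature and Abreu's equations, {\it J. Differential Equations} 260 (2016).

\bibitem[LS]{LS} N. Q. Le, O. Savin, Boundary regularity for solutions to the linearized Monge-Amp\`ere equations, {\it Arch. Ration. Mech. Anal.} 210 (2013).

\bibitem[SS]{SS} L. Silvestre, B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, {\it Comm. Partial Differential Equations} 39 (2014).

\bibitem[Sm]{Sm} S. Smale, An infinite dimensional version of Sard's theorem, {\it Amer. J. Math.} 87 (1965).

\bibitem[T]{T} N. S. Trudinger, On the Dirichlet problem for Hessian equations, {\it Acta Math.} 175 (1995).

\bibitem[TW]{TW} N. S. Trudinger, X.-J. Wang, Boundary regularity for the Monge-Amp\`ere and affine maximal surface equations, {\it Ann. of Math.} 167 (2008).

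\bibitem[vC]{vC} C. van Coevering, K\"ahler-Einstein metrics on strictly pseudoconvex domains, {\it Ann. Global Anal. Geom.} 42 (2012).

\bibitem[W]{W} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations, {\it Math. Res. Lett.} 19 (2012).

\bibitem[Y]{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I, {\it Comm. Pure Appl. Math.} 31 (1978).

\end{thebibliography}

\end{document}
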